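\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{paragr}[thm]{}
\newtheorem*{notations}{Notations and Terminology}
\numberwithin{equation}{section}

\newcommand{\Or}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cre}{\operatorname{cr}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the coherence of oplax $n$-functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
All formal diagrams of constraints of a normalised oplax $n$-functor out of a linear order commute exactly when parallel $n$-cells of Street's orientals are always joined by a zigzag of $(n+1)$-cells. We prove this coherence theorem for $n\le 5$ and we disprove it for every $n\ge 8$. The counterexample grows out of an explicit hom-category of the ninth oriental, which refutes a conjecture of Ara and Maltsiniotis. The same configuration shows that the two higher Stasheff--Tamari orders on the triangulations of the cyclic polytope $C(12,6)$ are different. Thus the conjecture of Edelman and Reiner that these orders agree is false, contrary to a proof in the literature.
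\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An oplax functor $F$ from a category to a $2$-category comes with constraint cells $F(gf)\Rightarrow F(g)F(f)$, and the cocycle condition forces all formal diagrams of these cells to commute. Street's orientals $\Or_m$ were introduced in~\cite{Street} to express the cocycle conditions of every dimension. A normalised oplax functor from $\Delta^m=\{0<\dots<m\}$ to a strict $n$-category is a strict functor out of $\Or_m$, and the formal composites of its constraints are the images of the cells of~$\Or_m$.

In~\cite{Gagna}, Gagna works out a notion of normalised oplax $3$-functor guided by these shapes. He also computes, in all dimensions, the strict $\infty$-category classifying the normalised oplax functors out of a category with no non-trivial split monomorphism. Its higher homs turn out to be sums of homs of orientals. The Thomason model structure of~\cite{AMThomason} which motivated his work has since been constructed~\cite{OpenAI}. The present paper deals with an algebraic question that this computation raises: \emph{does the cocycle condition still force all formal diagrams to commute in dimension $n$?}

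Given parallel $(n-1)$-cells $x$ and $y$ of an oriental, order the $n$-cells from $x$ to $y$ by the existence of an $(n+1)$-cell between them. The question is whether the resulting poset $P(x,y)$ is connected whenever it is non-empty. Ara and Maltsiniotis conjecture a much stronger statement in the introduction of~\cite{AM}: every non-empty hom-category between parallel cells of an oriental should have both a quasi-initial and a quasi-final object. In particular $P(x,y)$ should have a least and a greatest element. They prove their conjecture when $x$ and $y$ are $1$-cells. We obtain the following answer.
\begin{itemize}
\item For $n\le 5$, a non-empty $P(x,y)$ has a greatest element, and for $n\le4$ it also has a least one. So coherence holds for $n\le 5$ (Theorem~\ref{thm:low}).
\item For $n=5$ the least element can be missing, already in $\Or_9$. So the conjecture of Ara and Maltsiniotis is false (Theorem~\ref{thm:AM}).
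\item For every $n\ge 8$, the oriental $\Or_{n+5}$ has two parallel $n$-cells which no zigzag of $(n+1)$-cells joins. So coherence fails for $n\ge8$ (Theorem~\ref{thm:main}).
\end{itemize}
We do not settle the dimensions $n=6$ and $n=7$.

The cells of orientals are also objects of discrete geometry. Kapranov and Voevodsky~\cite{KV} observed that the $d$-cells with the largest possible boundary are the triangulations of the $d$-dimensional cyclic polytope, and that the $(d+1)$-cells between them are sequences of increasing bistellar flips. The poset so obtained is the \emph{first higher Stasheff--Tamari order}. Edelman and Reiner~\cite{ER} defined a \emph{second} order, in which a triangulation is below another when its lift to dimension $d+1$ is pointwise lower. They conjectured that the two orders coincide and proved it for $d\le 3$. In categorical terms, the conjecture says that the existence of a cell between two given cells is decided by comparing their positions in space. We show that
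\begin{itemize}
\item the two orders differ for the cyclic polytope with $12$ vertices in dimension~$6$ (Theorem~\ref{thm:ER});
\item the conjecture that all non-contractible intervals of the first order come from polytopal subdivisions (see~\cite{Reiner,RR}) fails for $14$ vertices in dimension~$7$ (Corollary~\ref{coro:intervals}).
\end{itemize}
The first of these statements contradicts the main theorem of Williams~\cite{WilliamsEqual}, which asserts that the two orders always agree. We have not located the step of that paper which fails. Our argument is independent of it and can be checked by hand. Remark~\ref{rem:lists} lists the two triangulations, so that the reader can also test them by machine.

All the negative results come from one configuration on ten vertices. It consists of two triangulations $x\le y$ in dimension $4$ and a set of eight triangles of $x$ that block one another. A sequence of flips from $x$ to $y$ can break the deadlock by creating the triangle $137$, or by creating the triangle $268$, but it cannot stay within the triangles common to the two sequences that do so. Adding a first and a last vertex lets us impose both restrictions at once, which separates the two orders. Adding two more vertices confines the cells of one hom-category to the two sides of this barrier.

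Let us indicate the closest earlier work. Rambau~\cite{Rambau} proved that all triangulations of a cyclic polytope are connected by flips, which is the case of coherence where $x$ and $y$ are the extreme cells. Our induction on the first and the last vertex follows his method, and our cone operators are contractions in the sense of~\cite{AM}. Connectedness for $n\le4$ can also be extracted from the study of intervals in~\cite{ER}. We rely on the description of triangulations in even dimension by Oppermann and Thomas~\cite{OT}. Lemmas~\ref{lem:created} and~\ref{lem:second} are elementary parts of the descriptions in~\cite{WilliamsNew}; we include their proofs. The failure of the lattice property for ten vertices in dimension $5$, of which our configuration is a refinement, is reported in~\cite{ERR}. For the higher Bruhat orders, Ziegler~\cite{Ziegler} showed that the analogues of the two orders differ. Two appendices collect the facts on orientals and cyclic polytopes that we use.

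\begin{notations}
All higher categories are strict. For a finite non-empty linear order $V$, we write $\Or_V$ for the oriental with vertex set $V$, so that $\Or_m=\Or_{\{0,\dots,m\}}$. A \emph{$p$-simplex} is a strictly increasing word $v_0\cdots v_p$ in $V$. A \emph{$p$-chain} is an integral combination of $p$-simplices, and $\partial$ is the usual differential. A chain is \emph{positive} if none of its coefficients is negative; this includes the zero chain.

For positive $p$-chains $z$ and $z'$, we denote by $P(z,z')$ the set of positive $(p+1)$-chains $w$ with $\partial w=z'-z$. We write $w\colon z\to z'$ for such a chain, and $z\le z'$ if one exists. This is a partial order by~\ref{par:steiner}, and it is the only order on chains that we use.
\end{notations}

\section{Normalised oplax functors and orientals}

\subsection*{Recall: normalised oplax functors out of a category}

\begin{paragr}
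Let $N$ be the Street nerve and let $c_n$ be its left adjoint, with values in $n$-categories. A \emph{normalised oplax $n$-functor} from a category $A$ to an $n$-category $B$ is a simplicial map $N(A)\to N(B)$, that is, an $n$-functor $c_nN(A)\to B$. For $n=3$ this agrees with the cellular definition of~\cite{Gagna}. The $n$-category $c_nN(\Delta^m)$ is obtained from $\Or_m$ by identifying the $n$-cells that are joined by a zigzag of $(n+1)$-cells.
\end{paragr}

\begin{definition}
We say that \emph{coherence holds in dimension $n$} if, for every $m$, every normalised oplax $n$-functor with source $\Delta^m$ takes the same value on any two parallel $n$-cells of~$\Or_m$.
\end{definition}

\begin{paragr}
Let $x$ and $y$ be the top chains of two parallel $(n-1)$-cells of $\Or_V$. By~\ref{par:steiner}, the $n$-cells between them are the elements of $P(x,y)$, and $z\le z'$ holds in this set exactly when there is an $(n+1)$-cell from $z$ to $z'$. If $P(x,y)$ is non-empty, we call it a \emph{hom-poset of dimension $n$}. Considering the universal oplax $n$-functor, we see that coherence holds in dimension $n$ if and only if every hom-poset of dimension $n$ is connected.
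\end{paragr}

\subsection*{Cones}

\begin{paragr}
Write $V=\{0<\dots<m\}$ and call \emph{pair} a word of two consecutive vertices. Let $\lambda$ be the linear operator which prepends the vertex $0$ to a simplex, and let $\mu$ be the one which appends the vertex $m$; the result is zero if a vertex gets repeated. These operators commute and preserve positivity. For a chain $z$ of degree $p\ge1$,
\begin{equation}\label{eq:cones}
\partial\lambda z=z-\lambda\partial z,\qquad \partial\mu z=\mu\partial z+(-1)^{p+1}z .
\end{equation}
The same formulas hold for the chains $Lz$ and $zR$ obtained by adjoining a new least vertex $L$ or a new greatest vertex $R$.

Let $t_{2e-1}$ be the sum of the simplices made of $e$ disjoint pairs. Set $t_{2e}=\mu t_{2e-1}$ and $s_d=\lambda t_{d-1}$, with $s_0$ and $t_0$ the first and the last vertex. The chains $s_d$ and $t_d$ are the iterated sources and targets of the principal cell of $\Or_V$, and $\partial s_d=\partial t_d=t_{d-1}-s_{d-1}$. We put
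\[
S(V,0)=V,\qquad S(V,d)=P(s_{d-1},t_{d-1})\quad (d\ge1).
\]
This is the first higher Stasheff--Tamari poset (see~\ref{par:cyclic}).

We need one more positive operator. Set
\[
h(v_0)=\sum_{v_0\le j<m}(j,j+1),\qquad h(v_0\cdots v_p)=\sum_{v_0\le j<v_1-1}(j,j+1,v_1,\dots,v_p).
\]
The boundaries of these sums telescope, giving $\partial h(v)=t_0-v$ on vertices and $\partial h+h\partial=-1$ in positive degrees. Moreover $ht_d=0$ and $hs_d=t_{d+1}$.
\end{paragr}

\begin{lemma}\label{lem:bounds}
Let $x\in S(V,d)$. Then $\lambda x\colon s_d\to x$ and $hx\colon x\to t_d$. Moreover $\mu x\colon x\to t_d$ if $d$ is even, and $\mu x\colon s_d\to x$ if $d$ is odd.
\end{lemma}

\begin{proof}
The case $d=0$ is clear. Otherwise apply the three homotopy formulas to $x$ and use $\partial x=t_{d-1}-s_{d-1}$. We have $\lambda\partial x=s_d$ and $h\partial x=-t_d$, while $\mu\partial x$ is $t_d$ for even $d$ and $-s_d$ for odd~$d$.
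\end{proof}

\begin{lemma}\label{lem:whisker}
Every hom-poset of dimension $d+1$ is of the form $P(x,y)$ with $x,y\in S(V,d)$.
\end{lemma}

\begin{proof}
The poset $P(x,y)$ depends only on $y-x$. So it suffices to find, for the top chains $x,y$ of parallel $d$-cells, a positive chain $c$ with $x+c,\,y+c\in S(V,d)$. For $d=0$ take $c=0$. For $d\ge1$, let $x^-$ and $x^+$ be the top chains of the common source and target. By induction there is a positive $c'$ with $x^\pm+c'\in S(V,d-1)$. Take $c=\lambda(x^-+c')+h(x^++c')$.
\end{proof}

\begin{paragr}\label{par:links}
Let $d\ge1$, and let $x''$ and $x'$ be positive chains on a linear order $V'$. Comparing the terms with and without the new vertex in~\eqref{eq:cones} gives the following.
\begin{enumerate}
\item[(a)] $Lx''+x'$ lies in $S(\{L\}\cup V',d)$ if and only if $x''\in S(V',d-1)$ and $x'\colon x''\to t_{d-1}$.
\item[(b)] For odd $d$, the chain $x''R+x'$ lies in $S(V'\cup\{R\},d)$ if and only if $x''\in S(V',d-1)$ and $x'\colon s_{d-1}\to x''$.
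\end{enumerate}
Here $s_{d-1}$ and $t_{d-1}$ are computed in $V'$.
\end{paragr}

\section{Coherence in low dimensions}

\begin{lemma}\label{lem:step}
Let $n\ge2$ and suppose that all hom-posets of dimension $n-1$ have a least element. Then all hom-posets of dimension $n$ have a greatest element. If $n$ is even, they also have a least element.
\end{lemma}

\begin{proof}
Consider $P(x,y)$ with $x,y\in S(V,n-1)$. We argue by induction on $|V|$. If $|V|\le n+1$, then $\partial$ is injective on $n$-chains and the poset has a single element.

Otherwise write $V=\{L\}\cup V'$ and decompose chains as in~\ref{par:links}(a). A positive chain $z=Lz''+z'$ lies in $P(x,y)$ if and only if
\[
z''\colon y''\to x''\quad\text{and}\quad z'\colon z''+x'\to y'.
\]
Let $z_0$ be the least element of $P(y'',x'')$ and choose $w\colon z_0\to z''$. Then
\[
z\le z+\partial(Lw)=Lz_0+(z'+w).
\]
The elements of $P(x,y)$ of the form $Lz_0+z'$ correspond to those of $P(z_0+x',y')$. This is a hom-poset of $\Or_{V'}$, since $z_0+x'$ and $y'$ both go from $y''$ to $t_{n-2}$. By induction it has a greatest element $z_1$, and $Lz_0+z_1$ is greatest in $P(x,y)$.

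Now let $n$ be even, write $V=V'\cup\{R\}$ and use~\ref{par:links}(b). A positive chain $z=z''R+z'$ lies in $P(x,y)$ if and only if $z''\colon x''\to y''$ and $z'\colon x'+z''\to y'$. With $z_0$ least in $P(x'',y'')$ and $w\colon z_0\to z''$, we get
\[
z\ge z-\partial(wR)=z_0R+(z'+w).
\]
We conclude by taking the least element of the hom-poset $P(x'+z_0,y')$.
\end{proof}

The lemma says nothing about least elements in odd dimension. In dimension $3$ they are provided by a separate argument.

\begin{prop}\label{prop:three}
Every hom-poset of dimension $3$ has a least element.
\end{prop}

\begin{proof}
Let $x\le y$ in $S(V,2)$; these are triangulations of a polygon. Recall that $pq\wr ac$ means $p<a<q<c$. Call an edge $pq$ \emph{allowed} if there is no diagonal $ac$ of $x$ with $pq\wr ac$ and no diagonal $ac$ of $y$ with $ac\wr pq$. By Lemma~\ref{lem:second}, all edges of a triangulation between $x$ and $y$ are allowed. Since an element of $P(x,y)$ is a sequence of flips, all edges of its simplices are allowed too.

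Fix a diagonal $ac$ of $x$. Let $r$ and $r'$ be the chain maps induced by the monotone maps which collapse onto $a$ the sets $\{v\le a\}$ and $\{a\le v<c\}$ respectively, and put
\[
\rho_{ac}=r+r'-rr'.
\]
A simplex with no edge $pq\wr ac$ is fixed by $r$ or by $r'$, hence by $\rho_{ac}$. A simplex with such an edge is killed by $rr'$, so its image is positive and has no such edge. Thus $\rho_{ac}$ is a positive chain map. It fixes the sides of the polygon, and so acts monotonically on $S(V,2)$.

Let $\nu\le x$. Then $\rho_{ac}\nu\le\rho_{ac}x=x$, so no edge of $\rho_{ac}\nu$ crosses $ac$ in either direction. Hence $ac$ is a diagonal of $\rho_{ac}\nu$. Any diagonal $a'c'$ common to $\nu$ and $x$ also survives in $\rho_{ac}\nu$. Indeed, the triangles of $\nu$ with vertices in $[a',c']$ form a positive chain whose boundary consists of $a'c'$ and of sides of the polygon, and $\rho_{ac}$ fixes this boundary.

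Therefore the composite of the maps $\rho_{ac}$, over all diagonals of $x$, sends $s_2$ to $x$. It sends $t_2$ to a triangulation above $y$. Follow it by the mirror-image maps attached to the diagonals of $y$. We obtain a positive chain map $\rho$ which fixes every simplex with allowed edges and satisfies $\rho s_2=x$ and $\rho t_2=y$.

In particular $\rho s_3\in P(x,y)$. For $z\in P(x,y)$, the chain $\lambda x+z+hy$ lies in $S(V,3)$, so it is above $s_3$. The chains $\rho\lambda x$ and $\rho hy$ are positive cycles, hence zero. Applying $\rho$ gives $\rho s_3\le z$.
\end{proof}

\begin{thm}\label{thm:low}
Hom-posets of dimension at most $5$ have a greatest element, and those of dimension at most $4$ have a least element. Hence coherence holds in dimension $n$ for $n\le5$.
\end{thm}

\begin{proof}
A hom-poset of dimension $1$ consists of the increasing paths between two vertices; the shortest is least and the longest is greatest. Lemma~\ref{lem:step} then gives both extremes in dimension $2$ and a greatest element in dimension $3$. Together with Proposition~\ref{prop:three}, it gives both extremes in dimension $4$ and a greatest element in dimension~$5$.
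\end{proof}

\begin{rem}
Let $A$ be a category whose only split monomorphisms are identities. By the strictification theorem of~\cite{Gagna}, the hom between two $1$-cells of $c_\infty N(A)$ is a sum of homs of orientals. Parallel cells of dimension at least $3$ lie in the same summand. So for $3\le n\le5$, any two parallel $n$-cells of $c_nN(A)$ are equal.
\end{rem}

\section{Case study: $\Or_9$}

From now on $V=\{0,\dots,9\}$, $s=s_4$ and $t=t_4$. Following~\ref{par:OT}, we identify an element of $S(V,4)$ with its set of $15$ internal triangles, and we denote by $A\mapsto B$ the flip which destroys $A$ and creates $B$. Its $5$-simplex is $A\cup B$. Such a flip can be performed as soon as $A\wr B$ and $A$ is the only triangle present which crosses~$B$. A flip never creates a triangle containing $0$, and never destroys one containing $9$. We call \emph{inner} the internal triangles containing neither $0$ nor $9$.

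\begin{paragr}\label{par:data}
The triangulation $s$ consists of the internal triangles containing $0$, and $t$ of those containing $9$. Consider
\begin{align*}
x&=\{135,136,146,\ 026,027,028,036,037,038,046,047,048,057,058,068\},\\
y&=\{358,368,468,\ 139,149,159,169,179,249,259,269,279,359,369,379\}.
\end{align*}
The flips $024\mapsto135$, $025\mapsto136$, $035\mapsto146$ and the flips $358\mapsto469$, $368\mapsto479$, $468\mapsto579$ give the chains
\begin{align*}
u&=012345+012356+013456\colon s\to x,\\
v&=345689+346789+456789\colon y\to t.
\end{align*}
Let $w_1\colon x\to y$ be the sum of the simplices of the following twenty flips, performed row by row:
\[
\begin{array}{ccccc}
026\mapsto137&027\mapsto138&057\mapsto468&047\mapsto368&037\mapsto168\\
036\mapsto148&046\mapsto158&146\mapsto358&028\mapsto139&038\mapsto149\\
048\mapsto159&058\mapsto169&068\mapsto179&148\mapsto359&158\mapsto369\\
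168\mapsto379&138\mapsto279&137\mapsto269&136\mapsto259&135\mapsto249.
\end{array}
\]
Consider the $6$-simplices $f_1=0123678$ and $f_2=1236789$, and put
\[
w_{12}=w_1+\partial f_2,\qquad w_2=w_{12}-\partial f_1 .
\]
The negative terms of $\partial f_2$ are $136789$, $123789$ and $123679$, and they occur in $w_1$. The positive terms of $\partial f_1$ are $013678$, $012378$ and $012367$, which occur in $w_1$, and $123678$, which occurs positively in $\partial f_2$. Hence $w_{12}$ and $w_2$ are positive, and so belong to $P(x,y)$. Finally set
\[
E_i=u+w_i+v\in S(V,5),\qquad i\in\{1,2,12\}.
\]
\end{paragr}

\begin{paragr}
We say that the simplex $v_0\cdots v_5$ \emph{creates} the triangle $v_1v_3v_5$. For a $5$-chain $w$, let $\cre(w)$ be the corresponding linear combination of triangles. If $w$ is positive, the triangles \emph{created by $w$} are those occurring in $\cre(w)$.
\end{paragr}

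\begin{lemma}\label{lem:created}
We have $\cre\bigl(\partial(v_0\cdots v_6)\bigr)=v_1v_3v_5$. Hence if $w\le w'$, every triangle created by $w$ is created by $w'$.
\end{lemma}

\begin{proof}
For $i=0,1,2$, the faces omitting $v_{2i}$ and $v_{2i+1}$ have opposite signs and create the same triangle. The face omitting $v_6$ remains.
\end{proof}

\begin{paragr}
Set
\[
\EE=\{135,136,138,146,148,158,168,358,368,468\}.
\]
The inner triangles created by $E_1$ are those of $\EE\cup\{137\}$, each created once. By the lemma, the inner triangles created by $E_2$ are those of $\EE\cup\{268\}$.

Call $\nu\in S(V,4)$ \emph{admissible} if $x\le\nu\le y$ and all inner triangles of $\nu$ lie in $\EE$. The triangles of such a $\nu$ containing $0$ belong to $x$, and those containing $9$ belong to $y$. Both $x$ and $y$ are admissible. We say that $\nu$ is \emph{locked} if it contains the set
\[
\Sigma=\{026,027,037,038,046,048,058,146\}.
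\]
Thus $x$ is locked and $y$ is not.
\end{paragr}

\begin{lemma}\label{lem:lock}
Let $\nu'$ and $\nu$ be admissible, and let $w\colon\nu'\to\nu$ be such that every inner triangle created by $w$ lies in $\EE$. Then $\nu$ is locked if and only if $\nu'$ is.
\end{lemma}

\begin{proof}
Write $w$ as a sequence of flips. All the intermediate triangulations are admissible, so we may assume that $w$ is a single flip. Suppose that just one of its two ends is locked. Then the other is obtained from it by exchanging some $A\in\Sigma$ for a triangle $B$ which crosses $A$ and no other element of $\Sigma$.

If $B\wr A$, then $A$ does not contain $0$. So $A=146$ and $B$ is $025$ or $035$. Neither belongs to $x$, which contradicts admissibility.

If $A\wr B$, then $B$ does not contain $0$. So $B$ is in $\EE$ or is one of the twelve triangles of $y$ containing $9$. The following table covers all these cases.
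\[
\begin{array}{l|l}
B&\text{elements $A'$ of $\Sigma$ with }A'\wr B\\ \hline
135,\ 136,\ 146,\ 368,\ 468&\text{none}\\
138,\ 148,\ 158,\ 139,\ 149,\ 159&\text{at least }026,\ 027\\
168,\ 169&\text{at least }027,\ 037\\
249,\ 259&\text{at least }037,\ 038\\
358,\ 359&\text{at least }046,\ 146\\
179,\ 269,\ 279,\ 369,\ 379&\text{at least }048,\ 058
\end{array}
\]
In no case is there exactly one such element.
\end{proof}

\begin{thm}\label{thm:AM}
The elements $w_1$ and $w_2$ have no common lower bound in $P(x,y)$. In particular, the hom-category of $\Or_9$ between the $4$-cells $x$ and $y$ is non-empty and has no quasi-initial object.
\end{thm}

\begin{proof}
Let $w\in P(x,y)$ be below $w_1$ and $w_2$. By Lemma~\ref{lem:created}, every inner triangle created by $w$ lies in $\EE$. Lemma~\ref{lem:lock} then says that $y$ is locked, which is false. A quasi-initial object in the sense of~\cite{AM} has in particular an arrow to every object, so it would be a least element of $P(x,y)$.
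\end{proof}

\section{The two higher Stasheff--Tamari orders}

\begin{paragr}
Let $V^+=\{L\}\cup V\cup\{R\}$, with $L$ least and $R$ greatest. Every chain on $V^+$ of degree $d\ge3$ can be written uniquely as
\[
[\nu;A,B;C]=L\nu R+LA+BR+C,
\]
where $\nu,A,B,C$ are chains on $V$ of degrees $d-2,d-1,d-1,d$. Inside brackets, $0$ will always denote the zero chain. By~\eqref{eq:cones},
\begin{equation}\label{eq:bracket}
\partial[\nu;A,B;C]=\bigl[-\partial\nu;\ (-1)^d\nu-\partial A,\ \nu+\partial B;\ A+(-1)^dB+\partial C\bigr].
\end{equation}
Write $s_d^+$ and $t_d^+$ for the extreme chains of $V^+$. We have $s_5^+=[t_3;0,0;0]$ and $t_5^+=[s_3;s,t;t_5]$. So a positive chain $[\nu;A,B;C]$ lies in $S(V^+,6)$ if and only if
\begin{equation}\label{eq:six}
\nu\in S(V,4),\qquad A\colon s\to\nu,\qquad B\colon\nu\to t,\qquad C\colon A+B\to t_5 .
\end{equation}
Moreover, any $[w;p,q;r]\colon[\nu;A,B;C]\to[\nu';A',B';C']$ between such chains satisfies
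\begin{equation}\label{eq:seven}
w\colon\nu'\to\nu,\qquad p\colon A'+w\to A,\qquad q\colon B+w\to B'.
\end{equation}
\end{paragr}

\begin{paragr}
Choose any $g\colon E_{12}\to t_5$, for instance $g=hE_{12}$. Since $f_1\colon E_2\to E_{12}$ and $f_2\colon E_1\to E_{12}$, the criterion~\eqref{eq:six} shows that the chains
\begin{align*}
X&=[y;\ u+w_2,\ v;\ f_1+g],& X^-&=[y;\ u+w_{12},\ v;\ g],\\
Y&=[x;\ u,\ w_1+v;\ f_2+g],& Y^+&=[x;\ u,\ w_{12}+v;\ g]
\end{align*}
belong to $S(V^+,6)$. They are therefore triangulations of the cyclic polytope $C(12,6)$. By~\eqref{eq:bracket} we have
\begin{align*}
[0;f_1,0;0]&\colon X^-\to X, & [w_1;f_2,0;0]&\colon X^-\to Y,\\
[0;0,f_2;0]&\colon Y\to Y^+, & [w_2;0,f_1;0]&\colon X\to Y^+.
\end{align*}
The two chains on the left are single flips, namely $L137\mapsto0268$ and $1379\mapsto268R$.
\end{paragr}

\begin{thm}\label{thm:ER}
The triangulation $X$ of $C(12,6)$ is below $Y$ in the second higher Stasheff--Tamari order, but not in the first.
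\end{thm}

\begin{proof}
Suppose that $X$ is not below $Y$ in the second order. By Lemma~\ref{lem:second} there are internal tetrahedra $A$ of $X$ and $B$ of $Y$ with $B\wr A$. Since $X^-\le Y$, the same lemma shows that $A$ is not in $X^-$; so $A=0268$. Since $X\le Y^+$, it shows that $B$ is not in $Y^+$; so $B=1379$. But $1379\wr0268$ is false.

Suppose now that there is a positive chain $[w;p,q;r]\colon X\to Y$. By~\eqref{eq:seven} we get $w\colon x\to y$ with $p\colon w\to w_2$ and $q\colon w\to w_1$. This contradicts Theorem~\ref{thm:AM}.
\end{proof}

\begin{rem}\label{rem:lists}
Here are the $35$ internal tetrahedra of $X$ and of $Y$, for one choice of $g$. Let $x_0$ be the set of the twelve triangles of $x$ containing $0$, and let $y_9$ be the set of the twelve triangles of $y$ containing $9$. Put
\[
G=\{0368,0468,1357,1358,1359,1368,1369,1468\}.
\]
Then
\begin{align*}
X&=\bigl\{LT: T\in\EE\cup\{268\}\cup y_9\bigr\}\cup\{358R,368R,468R\}\cup G\cup\{0268\},\\
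Y&=\{L135,L136,L146\}\cup\bigl\{TR: T\in\EE\cup\{137\}\cup x_0\bigr\}\cup G\cup\{1379\}.
\end{align*}
With these lists, the theorem can be verified using only~\ref{par:OT} and Lemma~\ref{lem:second}.
\end{rem}

\section{Incoherence}

We now construct a hom-poset of dimension $8$ whose elements project to triangulations in $S(V^+,6)$. The boundary of this hom-poset will force the underlying triangulations of $C(10,4)$ to be admissible. We start with two cells $b$ and $a$ which enclose both $X$ and $Y$. The operators $\lambda$ and $\mu$ are those of~$V$.

\begin{paragr}
By~\eqref{eq:six}, the chains
\[
b=[t;\ E_2,\ 0;\ f_1+g]\quad\text{and}\quad a=[s;\ 0,\ E_1;\ f_2+g]
\]
belong to $S(V^+,6)$. Consider the positive $7$-chains
\begin{align*}
\beta_X&=[v;0,0;0],&\alpha_X&=[\lambda y;\ \lambda(u+w_2),\ \lambda(u+w_1);\ \lambda f_2],\\
\alpha_Y&=[u;0,0;0],&\beta_Y&=[\mu x;\ \mu(w_2+v),\ \mu(w_1+v);\ \mu f_1].
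\end{align*}
Since $f_1$ contains the vertex $0$ and $f_2$ contains the vertex $9$, we have
\begin{equation}\label{eq:f}
\lambda\partial f_1=f_1,\qquad \mu\partial f_2=f_2,\qquad w_2-w_1=E_2-E_1=\partial f_2-\partial f_1 .
\end{equation}
It follows that $\lambda\mu(E_2-E_1)=\lambda f_2-\mu f_1$. So we may define
\[
r_0=\lambda\mu E_1+\lambda f_2=\lambda\mu E_2+\mu f_1,\qquad c=[s_5;\ \lambda E_2,\ \mu E_1;\ r_0].
\]
\end{paragr}

\begin{lemma}\label{lem:fillers}
For $Z\in\{X,Y\}$ we have $\beta_Z\colon b\to Z$, $\ \alpha_Z\colon Z\to a$ and $\beta_Z+\alpha_Z\le c$. In particular $c\colon b\to a$.
\end{lemma}

\begin{proof}
Formula~\eqref{eq:bracket} gives at once
\[
\partial\beta_X=[y-t;-v,v;0]=X-b,\qquad \partial\alpha_Y=[s-x;-u,u;0]=a-Y.
\]
For $i=1,2$, formula~\eqref{eq:cones} gives
\[
\partial\lambda(u+w_i)=u+w_i-\lambda y,\qquad \partial\mu(w_i+v)=w_i+v-\mu x .
\]
Together with~\eqref{eq:f} it also gives
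\[
\lambda(w_2-w_1)+\partial\lambda f_2=f_2-f_1=\mu(w_2-w_1)+\partial\mu f_1 .
\]
Using Lemma~\ref{lem:bounds} for the first component, we obtain
\begin{align*}
\partial\alpha_X&=[s-y;\ -u-w_2,\ u+w_1;\ f_2-f_1]=a-X,\\
\partial\beta_Y&=[x-t;\ -w_2-v,\ w_1+v;\ f_2-f_1]=Y-b .
\end{align*}
Finally, we have
\[
\partial\lambda v=v+\lambda y-s_5,\qquad\partial\mu u=u+\mu x-s_5,\qquad\partial\lambda\mu E_i=\mu E_i-\lambda E_i .
\]
Hence~\eqref{eq:bracket}, in degree $8$, yields
\begin{align*}
\partial[\lambda v;0,\lambda\mu E_1;0]&=[s_5-v-\lambda y;\ \lambda v,\ \mu E_1-\lambda(u+w_1);\ \lambda\mu E_1],\\
\partial[\mu u;\lambda\mu E_2,0;0]&=[s_5-u-\mu x;\ \lambda E_2-\mu(w_2+v),\ \mu u;\ \lambda\mu E_2].
\end{align*}
By the two expressions for $r_0$, the right-hand sides are $c-\beta_X-\alpha_X$ and $c-\beta_Y-\alpha_Y$.
\end{proof}

\begin{paragr}
Put $k=[0;u,v;0]$, and note that $X-k$ and $Y-k$ are positive. The six simplices of $u+v$ are distinct and each is made of three pairs, so $t_5-u-v$ is positive. Therefore
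\[
\ell=t_5^+-\partial k=[s_3;\ x,\ y;\ t_5-u-v]
\]
is an element of $S(V^+,5)$.

Let $V^{++}$ be obtained from $V^+$ by adjoining one more least vertex and one more greatest vertex. We write its chains as $\lb W;\Pi,K;T\rb$, with components on $V^+$; formula~\eqref{eq:bracket} applies to them as well. Consider the positive $7$-chains
\[
\mathbf x=\lb \ell;\,k,\,k;\,0\rb,\qquad \mathbf y=\lb s_5^+;\,b,\,a;\,c\rb .
\]
Both have boundary $\lb s_4^+-t_4^+;-t_5^+,t_5^+;0\rb$. This is the chain $t_6-s_6$ of $V^{++}$, so $\mathbf x$ and $\mathbf y$ lie in $S(V^{++},7)$. By~\eqref{eq:bracket}, a positive chain $\lb W;\Pi,K;T\rb$ belongs to $P(\mathbf x,\mathbf y)$ if and only if
\begin{equation}\label{eq:eight}
W\colon s_5^+\to\ell,\qquad \Pi\colon b\to W+k,\qquad K\colon W+k\to a,\qquad T\colon\Pi+K\to c .
\end{equation}
In that case $W+k$ lies in $S(V^+,6)$, and we call it the \emph{shadow} of the element. Applying~\eqref{eq:bracket} in degree $9$ shows that comparable elements of $P(\mathbf x,\mathbf y)$ have comparable shadows.
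\end{paragr}

\begin{prop}\label{prop:eight}
The hom-poset $P(\mathbf x,\mathbf y)$ is not connected.
\end{prop}

\begin{proof}
Take an element of $P(\mathbf x,\mathbf y)$, with shadow $W+k=[\nu;A,B;C]$. We first show that $\nu$ is admissible. Since $W$ is positive, so are $A-u\colon x\to\nu$ and $B-v\colon\nu\to y$. Thus $x\le\nu\le y$. Apply~\eqref{eq:seven} to $\Pi$ and to $K$. We get positive chains $w'\colon\nu\to t$ and $w''\colon s\to\nu$ with
\begin{equation}\label{eq:bounds}
A+w'\le E_2,\qquad B+w''\le E_1 .
\end{equation}
The triangulation $s$ has no inner triangle. So each inner triangle of $\nu$ is created both by $A$ and by $w''$. By Lemma~\ref{lem:created} it is created by $E_2$ and by $E_1$, and hence lies in $\EE$.

Now take two comparable elements, with shadows $[\nu;A,B;C]\le[\nu';A',B';C']$. By~\eqref{eq:seven} there is $w\colon\nu'\to\nu$ with $A'+w\le A$ and $B+w\le B'$. A triangle created by $w$ is then created by $A$ and by $B'$. By~\eqref{eq:bounds}, applied to each of the two elements, it is created by $E_2$ and by $E_1$. So Lemma~\ref{lem:lock} applies, and $\nu$ is locked if and only if $\nu'$ is. Whether $\nu$ is locked therefore depends only on the connected component of the element.

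By Lemma~\ref{lem:fillers} and~\eqref{eq:eight}, there is an element with shadow $X$ and an element with shadow $Y$. For the first we have $\nu=y$, which is not locked. For the second we have $\nu=x$, which is locked.
\end{proof}

\begin{paragr}\label{par:suspension}
It remains to raise the dimension. Let $U$ be any finite linear order, and let $z_0,z_1\in S(U,d)$ with $d\ge1$. Adjoin a least vertex $L$ to $U$ and set $\sigma z=Lz+hz$. This operator is positive, and $\partial\sigma=-\sigma\partial$ in positive degrees. By Lemma~\ref{lem:bounds} and~\ref{par:links}(a), the chains $\sigma z_0$ and $\sigma z_1$ lie in $S(\{L\}\cup U,d+1)$. So $\sigma$ maps $P(z_0,z_1)$ to $P(\sigma z_1,\sigma z_0)$. The assignment $Lz''+z'\mapsto z''$ is an order-reversing map in the other direction, and it is a retraction of $\sigma$. Hence if $P(z_0,z_1)$ is disconnected, so is $P(\sigma z_1,\sigma z_0)$.
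\end{paragr}

The order $V^{++}$ has $14$ elements. Proposition~\ref{prop:eight} and the previous paragraph thus prove our main result.

\begin{thm}\label{thm:main}
For every $n\ge8$, the oriental $\Or_{n+5}$ has two parallel $n$-cells which are not joined by any zigzag of $(n+1)$-cells. Hence coherence fails in dimension~$n$: there is a normalised oplax $n$-functor with source $\Delta^{n+5}$ for which a formal diagram of constraints does not commute.
\end{thm}

\begin{paragr}
A subdivision of the cyclic polytope $C(U,d)$ into subpolytopes $C(H_i,d)$ determines the interval of $S(U,d)$ going from $\sum_i s_d(H_i)$ to $\sum_i t_d(H_i)$. We call such intervals \emph{facial}. It has been conjectured that every interval whose interior is not contractible is facial; see~\cite{Reiner,RR}.
\end{paragr}

\begin{coro}\label{coro:intervals}
The first higher Stasheff--Tamari poset of $C(14,7)$ has a non-facial interval whose interior is non-empty and disconnected.
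\end{coro}

\begin{proof}
By Proposition~\ref{prop:eight}, we can choose a minimal interval $[z_0,z_1]$ of $S(V^{++},7)$ such that $P(z_0,z_1)$ is disconnected. Each element of $P(z_0,z_1)$ triangulates the region between the lifts of $z_0$ and $z_1$. If one of them were a single simplex, it would be the only element. So each is a sequence of at least two flips.

The sets $P(z_0,\nu)+P(\nu,z_1)$, for $z_0<\nu<z_1$, therefore cover $P(z_0,z_1)$. Each of them is connected by minimality, and two of them meet whenever the corresponding $\nu$ are comparable. Hence the open interval is non-empty and disconnected.

If the interval were facial, the interior of the region would be the disjoint union of the interiors of the polytopes $C(H_i,8)$. Every element of $P(z_0,z_1)$ would then be a sum of elements of the $S(H_i,8)$. By Lemma~\ref{lem:bounds} it would lie above $\sum_i s_8(H_i)$, and $P(z_0,z_1)$ would be connected.
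\end{proof}

\appendix

\section{Steiner theory}

\begin{paragr}\label{par:steiner}
We use Steiner's description of the orientals~\cite{Steiner}, also recalled in~\cite{AM,Gagna}. An $n$-cell of $\Or_V$ is a family of positive $i$-chains $x_i^-,x_i^+$, for $0\le i\le n$, such that $x_0^\pm$ are vertices, $\partial x_i^\pm=x_{i-1}^+-x_{i-1}^-$ for $i\ge1$, and $x_n^-=x_n^+$. We call $x_n^\pm$ its \emph{top chain}. Sources and targets are obtained by truncating the family, and composition along an $(n-1)$-cell adds top chains. In particular, the $n$-cells between two parallel $(n-1)$-cells with top chains $x$ and $y$ correspond to the elements of $P(x,y)$.

The basis of simplices is unital and strongly loop-free. This has two consequences, for which we refer to~\cite{Steiner}.
\begin{enumerate}
\item[(a)] A positive cycle of degree at least $1$ is zero.
\item[(b)] An $n$-cell with non-zero top chain is a composite, along $(n-1)$-cells, of $n$-cells whose top chains are single simplices.
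\end{enumerate}
\end{paragr}

\section{Cyclic polytopes}

\begin{paragr}\label{par:cyclic}
Regard $V$ as a set of real numbers. The \emph{cyclic polytope} $C(V,d)$, also written $C(|V|,d)$, is the convex hull of the points $(v,v^2,\dots,v^d)$ for $v\in V$. Its triangulations with vertices in $V$, identified with the sums of their $d$-simplices, are the elements of $S(V,d)$. Adding the boundary of a $(d+1)$-simplex, when the result is positive, is a bistellar flip~\cite{KV,Rambau}. By~\ref{par:steiner}(b), every element of $P(z,z')$ is the sum of the simplices of a sequence of such flips.

A triangulation lifts, simplex by simplex, to a section of the projection $C(V,d+1)\to C(V,d)$. For even $d$ our flips raise this section, and for odd $d$ they lower it. So $\le$ is the \emph{first} higher Stasheff--Tamari order of~\cite{ER} for even $d$, and its opposite for odd~$d$. The \emph{second} order compares the sections pointwise. It contains the first.
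\end{paragr}

\begin{paragr}\label{par:OT}
Let $d=2e$. An $e$-simplex is \emph{internal} if it contains no pair and does not contain both the first and the last vertex. For $e$-simplices $A=a_0\cdots a_e$ and $B=b_0\cdots b_e$, we write $A\wr B$ if
\[
a_0<b_0<a_1<b_1<\dots<a_e<b_e ,
\]
and we say that $A$ and $B$ \emph{cross} if $A\wr B$ or $B\wr A$. Oppermann and Thomas~\cite{OT} prove the following.
\begin{enumerate}
\item[(a)] Taking internal $e$-faces is a bijection from the triangulations of $C(V,2e)$ to the sets of $\binom{|V|-e-2}{e}$ pairwise non-crossing internal $e$-simplices.
\item[(b)] Two triangulations are related by a flip if and only if these sets differ by a single element. The increasing flip with simplex $v_0\cdots v_{2e+1}$ replaces $v_0v_2\cdots v_{2e}$ by $v_1v_3\cdots v_{2e+1}$.
\end{enumerate}
\end{paragr}

\begin{lemma}\label{lem:second}
A triangulation $z$ of $C(V,2e)$ is below $z'$ in the second order if and only if there are no internal $e$-faces $A$ of $z$ and $B$ of $z'$ with $B\wr A$. In particular there are none if $z\le z'$.
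\end{lemma}

\begin{proof}
Suppose that the section of $z$ is strictly above that of $z'$ over some point. The difference of the two systems of barycentric coordinates of this point is a signed measure on $V$. Its moments of order at most $2e$ vanish and its moment of order $2e+1$ is positive. Its positive part lives on a simplex of $z$ and its negative part on a simplex of~$z'$.

Such a measure is a sum of minimal affine dependences whose signs agree with its own. At least one of them has a positive moment of order $2e+1$. A minimal dependence is a multiple of a divided difference on $2e+2$ points. Its signs alternate, and its moment of order $2e+1$ has the sign of its last coefficient. This gives faces $B\wr A$, which are automatically internal.

Conversely, if $B\wr A$, the divided difference on $A\cup B$ exhibits a common point of $A$ and $B$ over which the lift of $A$ is strictly higher.
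\end{proof}

\begin{thebibliography}{99}

\bibitem{AMThomason}
D.~Ara and G.~Maltsiniotis, \emph{Vers une structure de cat\'egorie de mod\`eles \`a la Thomason sur la cat\'egorie des $n$-cat\'egories strictes}, Adv. Math. \textbf{259} (2014), 557--654.

\bibitem{AM}
D.~Ara and G.~Maltsiniotis, \emph{Le type d'homotopie de la $\infty$-cat\'egorie associ\'ee \`a un complexe simplicial}, arXiv:1503.02720, 2015.

\bibitem{ERR}
P.~H. Edelman, J.~Rambau and V.~Reiner, \emph{On subdivision posets of cyclic polytopes}, European J. Combin. \textbf{21} (2000), 85--101.

\bibitem{ER}
P.~H. Edelman and V.~Reiner, \emph{The higher Stasheff--Tamari posets}, Mathematika \textbf{43} (1996), 127--154.

\bibitem{Gagna}
A.~Gagna, \emph{On a notion of oplax $3$-functor}, arXiv preprint, April 2020.

\bibitem{KV}
M.~M. Kapranov and V.~A. Voevodsky, \emph{Combinatorial-geometric aspects of polycategory theory: pasting schemes and higher Bruhat orders (list of results)}, Cahiers Topologie G\'eom. Diff\'erentielle Cat\'eg. \textbf{32} (1991), 11--27.

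\bibitem{OpenAI}
OpenAI, \emph{Thomason model structures in every strict higher dimension}, preprint, github.com/openai/math, September 2026.

\bibitem{OT}
S.~Oppermann and H.~Thomas, \emph{Higher-dimensional cluster combinatorics and representation theory}, J. Eur. Math. Soc. \textbf{14} (2012), 1679--1737.

\bibitem{Rambau}
J.~Rambau, \emph{Triangulations of cyclic polytopes and higher Bruhat orders}, Mathematika \textbf{44} (1997), 162--194.

\bibitem{RR}
J.~Rambau and V.~Reiner, \emph{A survey of the higher Stasheff--Tamari orders}, Associahedra, Tamari lattices and related structures, Progr. Math., vol.~299, Birkh\"auser, 2012, pp.~351--390.

\bibitem{Reiner}
V.~Reiner, \emph{The generalized Baues problem}, New perspectives in algebraic combinatorics, MSRI Publ., vol.~38, Cambridge Univ. Press, 1999, pp.~293--336.

\bibitem{Steiner}
R.~Steiner, \emph{Omega-categories and chain complexes}, Homology Homotopy Appl. \textbf{6} (2004), 175--200.

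\bibitem{Street}
R.~Street, \emph{The algebra of oriented simplexes}, J. Pure Appl. Algebra \textbf{49} (1987), 283--335.

\bibitem{WilliamsNew}
N.~J. Williams, \emph{New interpretations of the higher Stasheff--Tamari orders}, Adv. Math. \textbf{407} (2022).

\bibitem{WilliamsEqual}
N.~J. Williams, \emph{The two higher Stasheff--Tamari orders are equal}, arXiv:2106.01050.

\bibitem{Ziegler}
G.~M. Ziegler, \emph{Higher Bruhat orders and cyclic hyperplane arrangements}, Topology \textbf{32} (1993), 259--279.

\end{thebibliography}

\end{document}
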